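\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\g}{\mathbf g}
\newcommand{\J}{\mathsf J}
\newcommand{\W}{\mathsf W}
\newcommand{\Res}{\mathsf R}
\newcommand{\G}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\V}{\mathbf V}
\newcommand{\F}{\mathrm F}
\newcommand{\tf}{\tilde f}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Var}{Var}

\title{\bfseries\scshape Convergence and exact asymptotics of gradient descent for two-layer networks in the quadratic scaling}
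\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We train the network
\[
f(x;W)=\frac1{\sqrt p}\sum_{r=1}^pa_r\,\sigma(w_r\cdot x),
\]
together with an affine part fitted by least squares, on $n$ Gaussian samples in $\R^d$. The activation is smooth, the initialization is the standard one, and $\frac n{dp}\to\gamma_1$, $\frac pd\to\gamma_2$. We prove that gradient descent converges linearly to an interpolating network as soon as $\gamma_1$ is below a constant. A number of parameters proportional to $n$ is therefore enough, although the neurons move by a distance that does not vanish in the limit. We also compute the limits of the training error, the test error and the eigenvalue distribution of the neural tangent kernel, uniformly over all times including $t=\infty$. They are given by a closed recursion on Gaussian matrices.
\end{abstract}

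\section{Introduction}

Neural networks are trained by local search on a non-convex loss, and in practice the search succeeds once the number of parameters is a moderate multiple of the number of samples. Two basic tasks of the theory are to explain this and to predict the error of the network that is found. We address both for the two-layer network
\[
f(x;W)=\frac1{\sqrt p}\sum_{r=1}^pa_r\,\sigma(w_r\cdot x),\qquad W=(w_1,\dots,w_p)\in\R^{d\times p},
\]
with fixed output weights $A=\diag(a_1,\dots,a_p)$. Let the rows of $X\in\R^{n\times d}$ be the samples. Under gradient flow on the square loss, the vector of residuals solves $\rho'=-K(W)\rho$, where
\begin{equation}\label{eq:K}
K(W)=\frac1dXX^\top\odot\frac1p\,\sigma'(XW)A^2\sigma'(XW)^\top
\end{equation}
is the neural tangent kernel of the first layer \cite{JGH}. The second layer would add a matrix of rank at most $p$.

Benigni and Paquette \cite{BP} found the limiting eigenvalue distribution of $K$ at initialization in the \emph{quadratic scaling} $n\asymp dp\asymp d^2$, where samples and parameters are comparable in number. This spectrum determines the dynamics when the network stays close to its linearization \cite{COB}. In the quadratic scaling there is no reason for it to do so. Fitting $n$ residuals of order one with a kernel of order one moves each neuron by about $\sqrt{n/(dp)}$, which is comparable to its length. The kernel then depends on the data through the whole history of training. Does gradient descent still reach zero loss, and what network does it reach? Montanari and Zhong \cite{MZ} list these among the fundamental questions on interpolation.

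The convergence theorems that we know for general activations need many more parameters than samples. Polynomial overparametrization is used in \cite{DZPS}, and $dp\gtrsim n^2$ in \cite{OS}. The results of \cite{Dan,BAM} come within logarithmic factors of $n$, for specially chosen initializations. For the linearized model, interpolation and the test error are understood when $dp\ge n\log^Cn$ \cite{MZ}. Quadratic activations, and convergence from a good starting point, are treated in \cite{SJL}.

Exact descriptions of training go by the name of dynamical mean-field theory. They are proved in \cite{CCM,GTM} for fixed width, $n\asymp d$ and bounded time. For large width, Montanari and Urbani \cite{MU} replace the network by a Gaussian process and use methods of physics to predict a phase, at constant $n/(dp)$, in which gradient flow interpolates. Martin, Biroli and Bach \cite{MBB} derive equations for the quadratic activation with $p\asymp d$ and $n\asymp d^2$, again non-rigorously and under a conjectured Gaussian equivalence. In that quadratic model, such an equivalence is proved in \cite{NLS} for approximate message passing. See \cite{ZBG} for further work on the dynamics of networks of extensive width.

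This paper answers both questions when $n/(dp)$ is below a constant. Gradient descent converges to an interpolator, and its entire trajectory, end point included, has a deterministic limit. The main difficulty is that no logarithm can be lost. The regularity of the residual controls the Hessian of the loss, the Hessian controls the sensitivity of the trajectory exponentially, and the sensitivity in turn controls the regularity of the residual. Closing this loop requires operator norm bounds of the exact order for kernels whose weights have been trained on the same data.

\section{Main model and results}

\begin{ass}[Quadratic scaling]
We have $\alpha:=\frac n{dp}\to\gamma_1$ and $\frac pd\to\gamma_2$, with $\gamma_1,\gamma_2>0$.
\end{ass}

\begin{ass}[Data]
The $x_i$ are i.i.d.\ $\mathcal N(0,I_d)$ and $y_i=f^*(x_i)+\tau\xi_i$, with independent standard Gaussian $\xi_i$ and $\tau\ge0$. The teacher $f^*$ is the network with weights $W^*$ and output weights $A^*=\diag(a^*_r)$.
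\end{ass}

\begin{ass}[Weights]
The matrices $W^0$ and $W^*$ are independent of each other and of $(X,\xi)$, and have i.i.d.\ $\mathcal N(0,1/d)$ entries. The pairs $(a_r,a_r^*)$ are deterministic and take finitely many fixed values, each with a positive limiting frequency. Not all $a_r$ vanish.
\end{ass}

Neurons with the same pair $(a_r,a^*_r)$ form a \emph{class}. Since zeros are allowed, the teacher may be narrower or wider than the student, and the labels may be pure noise.

\begin{ass}[Activation]
The function $\sigma$ is smooth and not affine, and its derivatives of all orders $k\ge1$ are bounded.
\end{ass}

This covers $\tanh$, softplus, GELU and SiLU. In general $K$ has up to $d+1$ eigenvalues of order $d$, coming from the affine functions, and they would force a step size of order $1/d$. We therefore add an affine function to the network and fit its $d+1$ parameters by least squares at every step. Let $P$ be the orthogonal projection onto the range of $\bar X=(\mathbf 1,X)$, and $P^\perp=I-P$. Gradient descent on $\frac12\min_\beta|f(X;W)+\bar X\beta-y|^2$ reads
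\begin{equation}\label{eq:GD}
\rho^t=P^\perp\bigl(f(X;W^t)-y\bigr),\qquad W^{t+1}=W^t-\frac\eta d\sum_{i=1}^n\rho^t_i\,\nabla_Wf(x_i;W^t).
\end{equation}
The factor $1/d$ corresponds to a step $\eta$ for the matrix $\sqrt d\,W$, whose entries are of order one. We write $\mathrm{Train}(t)=|\rho^t|^2/n$, and $\mathrm{Test}(t)$ for the mean square error of the full predictor on a new sample.

To describe the limit we need some notation. For a centered Gaussian pair $(z,z')$ and functions $u,v$, let
\[
[u,v]_j=\E\,u(z)v(z')-\sum_{l<j}\frac{(\E zz')^l}{l!}\,\E u^{(l)}(z)\,\E v^{(l)}(z').
\]
This is the covariance of the parts of $u(z)$ and $v(z')$ of Hermite degree at least $j$. For a random $p\times p$ matrix $B$, let $\langle B\rangle$ be the diagonal matrix with entries $\lim_d\E B_{rr}$. For a diagonal matrix $D$, let $\avg D=\lim\frac1p\Tr D$. A Ginibre matrix is $d\times p$ with i.i.d.\ $\mathcal N(0,1/d)$ entries. A GOE matrix is $d\times d$ with $\E H_{ij}H_{kl}=(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})/d$. Finally $\mathsf N$ denotes a standard Gaussian variable.

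\begin{defn}[Effective process]\label{def:eff}
Set $\W^0=W^0$ and $S^*=\E\sigma''(\mathsf N)\,W^*A^*W^{*\top}$. Given $\W^0,\dots,\W^t$, define the following objects.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item Let $q(t,s)=\langle\W^{t\top}\W^s\rangle$. The diagonal matrices $[u,v]^{ts}_j$ and $c^t_l=\E\sigma^{(l)}(z)$ are computed entrywise from a pair $(z,z')$ with variances $q(t,t)$, $q(s,s)$ and covariance $q(t,s)$. Put $\Gamma^t=Ac_2^t$ and $S^t=\W^t\Gamma^t\W^{t\top}$.
\item For $s<t$, let $\G(t,s)$ be the derivative of $\W^t$ with respect to an additive perturbation of $\W^{s+1}$, with all deterministic coefficients held fixed. With an independent GOE matrix $H$ and Ginibre matrix $Z$, put
\begin{gather*}
\mu(t,s)=\bigl\langle\W^{t\top}H\,\G(t,s)[H\W^s\Gamma^s]\bigr\rangle,\qquad\nu(t,s)=\bigl\langle Z^\top\G(t,s)[Z]\bigr\rangle,\\
\chi(t,s)=\avg\bigl(\Gamma^t\mu(t,s)+A^2[\sigma',\sigma']_2^{ts}\nu(t,s)\bigr).
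\end{gather*}
These three quantities are zero for $s\ge t$.
\item With $\tau_*^2=\tau^2+\avg(A^{*2})[\sigma,\sigma]_3$, evaluated at $z=z'=\mathsf N$, put
\[
\cE(t,s)=\lim\frac1{2p}\E\Tr(S^t-S^*)(S^s-S^*)+\avg\bigl(A^2[\sigma,\sigma]_3^{ts}\bigr)+\tau_*^2 .
\]
As matrices indexed by time, put $R=(I+\eta\chi)^{-1}$ and $Q=R\,\cE R^\top$.
\item Put $\mathcal D^t=\sum_{s\le t}R(t,s)\mathcal B^{ts}-\eta\sum_{s<t}Q(t,s)\mathcal C^{ts}$, where
\begin{align*}
\mathcal B^{ts}&=(S^s-S^*)\W^t\Gamma^t+\W^t\Bigl(\tfrac12Ac_4^t\bigl\langle\W^{t\top}(S^s-S^*)\W^t\bigr\rangle+A^2[\sigma'',\sigma]_3^{ts}\Bigr)+\W^sA^2[\sigma',\sigma']_2^{ts},\\
\mathcal C^{ts}&=\W^t\bigl(Ac_4^t\mu(t,s)+A^2[\sigma''',\sigma']_2^{ts}\nu(t,s)\bigr)+\W^sA^2[\sigma'',\sigma'']_1^{ts}\nu(t,s).
\end{align*}
\end{enumerate}
The next iterate is
\begin{equation}\label{eq:eff}
\W^{t+1}=\W^t-\eta\gamma_1\mathcal D^t-\eta\sqrt{\gamma_1}\,\bigl(H^t\W^t\Gamma^t+\Xi^t\bigr).
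\end{equation}
Here $(H^t)$ and $(\Xi^t)$ are independent centered Gaussian processes, independent of $(W^0,W^*)$. The covariance of $H^t$ and $H^s$ is $Q(t,s)$ times the GOE covariance. The entries of $\Xi$ are independent processes with $\E\,\Xi^t_{jr}\Xi^s_{jr}=\frac1dQ(t,s)(A^2[\sigma',\sigma']_2^{ts})_{rr}$.
\end{defn}

Each $\W^t$ is a polynomial in Gaussian matrices and in diagonal matrices that are constant on classes. By Wick's formula all the limits above exist, so this is a closed deterministic recursion for the coefficients.

Let $\pi_t$ be the limiting eigenvalue distribution of the following operator on $\R^{d\times p}$:
\begin{equation}\label{eq:Q}
\cQ_t:\Delta\mapsto\Delta\bigl(U^\top U+A^2[\sigma',\sigma']^{tt}_2\bigr)+U\Delta^\top U,\qquad U=\W^t\Gamma^t .
\end{equation}
At $t=0$ this is the covariance tensor of \cite{BP}. Let $\varrho_t$ be the law on $[0,\infty)$ whose transform $\mathfrak s(\zeta)=\int(\lambda+\zeta)^{-1}\varrho_t(d\lambda)$ solves the Marchenko--Pastur equation
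\begin{equation}\label{eq:MP}
\frac1{\mathfrak s}=\zeta+\int\frac{\lambda\,\pi_t(d\lambda)}{1+\gamma_1\lambda\mathfrak s},\qquad\zeta>0.
\end{equation}
We can now state the main result. Put $\lambda_0=\avg(A^2)\Var\sigma'(\mathsf N)>0$.

\begin{thm}\label{thm:main}
Fix $0<\eta<2/\lambda_0$ and $|1-\eta\lambda_0|<\kappa<1$. There are $\gamma_*,C>0$, not depending on $\gamma_1$, such that the following holds for all $\gamma_1\le\gamma_*$.
\begin{enumerate}[label=(\roman*)]
\item With probability tending to one, $\mathrm{Train}(t)\le C\kappa^{2t}$ for all $t\ge0$. The iterates converge to a matrix $W^\infty$ that interpolates the data, and
\[
\frac{\gamma_1}C\le\frac1p\sum_{r=1}^p|w_r^\infty-w_r^0|^2\le C\gamma_1 .
\]
\item As $t\to\infty$, the quantities $Q(t,t)$, $\cE(t,t)$ and $\varrho_t$ converge to limits $0$, $\cE_\infty$ and $\varrho_\infty$. Let $\hat\varrho_t$ be the empirical eigenvalue distribution of $K(W^t)$, and let $d_L$ be the L\'evy distance. Then, in probability,
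\[
\sup_{t\in\mathbb N\cup\{\infty\}}\Bigl(|\mathrm{Train}(t)-Q(t,t)|+|\mathrm{Test}(t)-\cE(t,t)|+d_L(\hat\varrho_t,\varrho_t)\Bigr)\longrightarrow0 .
\]
In particular, the test error of the trained network converges to $\cE_\infty$.
\end{enumerate}
\end{thm}

The number of parameters is optimal up to the constant. When $\tau>0$, a smooth model with fewer than $n$ parameters interpolates with probability zero. We do not identify the largest possible $\gamma_*$, and we do not treat ReLU, non-Gaussian data or a trained second layer.

For odd activations the recursion becomes scalar.

\begin{cor}\label{cor:odd}
Suppose in addition that $\sigma$ is odd and $a_r=\pm1$. Then $q$ and $\nu$ are scalars, $\chi(t,s)=[\sigma',\sigma']_2^{ts}\nu(t,s)$ and $\cE(t,s)=[\sigma,\sigma]_3^{ts}+\tau_*^2$. Starting from $q(0,0)=1$, for $s\le t+1$,
\begin{align*}
\nu(t+1,s)&=\nu(t,s)+\mathbf 1_{s=t}-\eta\gamma_1\sum_{u\le t}\Lambda(t,u)\nu(u,s),\\
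q(t+1,s)&=q(t,s)-\eta\gamma_1\sum_{u\le t}\Lambda(t,u)q(u,s)+\eta^2\gamma_1\sum_{u<s}Q(t,u)[\sigma',\sigma']_2^{tu}\nu(s,u),
\end{align*}
where $\Lambda$ is defined by $\mathcal D^t=\sum_{u\le t}\Lambda(t,u)\W^u$. The trained network has limiting test error $\tau_*^2+\lim_t[\sigma,\sigma]_3^{tt}$. It is thus no better than the best affine predictor, whose limiting error is $\tau_*^2$.
\end{cor}

The proof of Theorem \ref{thm:main} has three steps.

\paragraph{Step 1: Convergence.} In Section \ref{sec:conv} we show that the residual is a Lipschitz function of the underlying Gaussian variables, with a constant that decays geometrically in time. Symmetry and concentration then bound the Hessian of the loss and the increments of the kernel, which propagates the Lipschitz bound. The key estimate, Lemma \ref{lem:C6}, bounds the norm of a Jacobian with trained weights without losing a logarithm. It uses integration by parts for resolvents, in the spirit of \cite{HT,BBvH}.

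\paragraph{Step 2: Replacing the samples.} In Section \ref{sec:eff} we fix a finite horizon and replace the samples one at a time by increments of the effective process. This combines the cavity method \cite{MPV} with a Lindeberg argument, as used for random features in \cite{HL}. The a priori bounds are proved for a class of algorithms that is closed under differentiation, an idea from the theory of tensor programs \cite{GY}.

\paragraph{Step 3: The kernel and the limit $t\to\infty$.} In Section \ref{sec:final} we adapt the argument of Bai and Zhou \cite{BZ} to trained weights. Step 1 then makes all the limits uniform in time.

\paragraph{Notation.} We write $|\cdot|$ and $|\cdot|_q$ for vector norms. For matrices, $\|\cdot\|$, $\|\cdot\|_\F$, $\|\cdot\|_\infty$ and $\|\cdot\|_{2\to4}$ are the operator, Frobenius, entrywise and $\ell^2\to\ell^4$ norms, and $\langle U,V\rangle=\Tr U^\top V$. All random variables are functions of a standard Gaussian vector $\g$, which contains the entries of $X$, $\xi$, $\sqrt dW^0$ and $\sqrt dW^*$. The derivative in $\g$ is $D$. A \emph{rotation} multiplies each $x_i$ and each $d\times p$ matrix by a fixed orthogonal matrix, and conjugates GOE matrices by it. An event is \emph{negligible} if its probability is at most $\exp(-d^c)$ for a constant $c>0$. We set $M=d^{1/50}$. The Gaussian tools that we use are in Appendix \ref{app}.

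\section{Convergence of gradient descent}\label{sec:conv}

In this section $\alpha$ is small. Constants, including those implied by $\lesssim$, do not depend on $\alpha$, $t$ or $d$, and $d$ is large depending on $\alpha$. Let $P_0=I-\frac1n\mathbf 1\mathbf 1^\top$. For an $n\times p$ matrix $\Psi$ with rows $\psi_i$, define two operators from $\R^{d\times p}$ to $\R^n$:
\[
\J(\Psi)\Delta=(dp)^{-1/2}\bigl(x_i^\top\Delta\psi_i\bigr)_{i\le n},\qquad\J^\circ(\Psi)=P_0\,\J(P_0\Psi).
\]
Their difference takes values in the range of $P$. Put
\begin{gather*}
\theta^t=\sqrt d\,W^t,\qquad V^t=W^{t+1}-W^t,\qquad v^t=\sqrt d\,V^t,\qquad\Psi(W)=\sigma'(XW)A,\\
\Psi_t=\Psi(W^t),\qquad\bar\Psi_t=\int_0^1\Psi(W^t+sV^t)\,ds,\qquad J_t=\J^\circ(\Psi_t),\qquad\bar J_t=\J^\circ(\bar\Psi_t).
\end{gather*}
Then $K(W^t)=\J(\Psi_t)\J(\Psi_t)^\top$, and \eqref{eq:GD} gives
\begin{equation}\label{eq:rec}
v^t=-\eta J_t^\top\rho^t,\qquad\rho^{t+1}=\rho^t+P^\perp\bar J_tv^t .
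\end{equation}

\begin{prop}\label{prop:conv}
If $\alpha$ is small enough, then outside a negligible event, for all $s\ge t\ge0$,
\[
|\rho^t|+|v^t|\lesssim\sqrt n\,\kappa^t,\quad\ \|W^t\|+\|J_t\|\lesssim1,\quad\ \|\bar J_t-J_0\|\lesssim\alpha^{1/50},\quad\ \|J_s-J_t\|\lesssim\kappa^t+d^{-1}.
\]
\end{prop}

To make the iterates smooth in $\g$, we replace $P^\perp$ by $P_0-\frac1nX_0\vartheta(\frac1nX_0^\top X_0)X_0^\top$. Here $X_0=P_0X$, and $\vartheta$ is smooth and compactly supported with $\vartheta(s)=1/s$ on $[\frac12,2]$. This changes nothing in a neighborhood of the event \eqref{eq:X1}, and $\sum_i\rho_i^t=0$ still holds everywhere. We first work up to time $T=\lceil10\log d/\log(1/\kappa)\rceil$. Since $\sigma'$ is bounded, all variables below and their gradients are at most $(d+|\g|)^{C\log^2d}$. Negligible events can therefore be ignored in expectations, and in $L^q$ norms with $q$ a small power of $d$.

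\subsection{The initial kernel and the Lipschitz bounds}

\begin{lem}\label{lem:init}
There is an event $\Omega_0$ with negligible complement on which \eqref{eq:X1}--\eqref{eq:X3} hold and
\begin{gather*}
\|W^0\|+\|W^*\|+\|\J^\circ(\sigma'(XW^*)A^*)\|\le C_0,\qquad|P_0(f(X;W^0)-y)|\lesssim\sqrt n,\\
\|J_0J_0^\top-\lambda_0P_0\|\le\alpha^{1/50},\qquad\Bigl\|\sum_ic_i(x_ix_i^\top-I)\Bigr\|_\F\lesssim d\,|c|\quad\text{for all }c\in\R^n.
\end{gather*}
\end{lem}

\begin{proof}
The bounds on $W^0$ and $W^*$ are standard. Given them, $f$ and $f^*$ are $C$-Lipschitz in $x$, which gives the bound on $P_0(f-y)$.

Let $\phi(x)$ be $A\sigma'(W^{0\top}x)$ minus its mean over $x$, and let $\Phi_i$ be $x_i\phi(x_i)^\top$ minus its mean. If $\|\Delta\|_\F=1$, the gradient of $x^\top\Delta\phi(x)$ is at most $|\Delta\phi(x)|+C|\Delta^\top x|$. Both terms are $C$-Lipschitz with bounded mean, so $\Phi_i$ has subexponential marginals by \eqref{eq:poincare}. Moreover $\|\Phi_i\|_\F^2/(dp)$ concentrates at $\lambda_0$. By Theorem \ref{thm:ALPT}, the Gram matrix of the $\Phi_i/\sqrt{dp}$ is $\lambda_0I+O(\sqrt\alpha\log\frac1\alpha)$. The operator $J_0$ differs from $P_0(\Phi_i)_i/\sqrt{dp}$ by an operator of norm $O(|\frac1n\sum_i\phi(x_i)|)=o(1)$. The same argument applies to the teacher and to the vectors $x_ix_i^\top-I$.
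\end{proof}

We will propagate six conditions at each time $t\le T$:
\begin{align}
|\rho^t|_8&\le\alpha^{-1/100}n^{1/8}\kappa^t,\tag{C1}\\
\|P_0\Psi_t\|_{2\to4}&\le\alpha^{-1/100}\sqrt d,\tag{C2}\\
\sup_{|w|\le C_0+1}\Bigl\|\sum_i\rho_i^t\sigma''(w\cdot x_i)x_ix_i^\top\Bigr\|&\le\alpha^{1/5}d^{3/2}\kappa^t,\tag{C3}\\
\|V^t\|&\le\alpha^{1/6}\kappa^t,\tag{C4}\\
\|XV^t\|_\infty&\le M\kappa^t,\tag{C5}\\
\|J_{t+1}-J_t\|+\|\bar J_t-J_t\|&\le\alpha^{1/50}\kappa^t.\tag{C6}
\end{align}
Let $Y_1,Y_2,\dots$ be the ratios of the left sides to the right sides, ordered first by time and then by label. Put $\Omega_k=\Omega_0\cap\{Y_1,\dots,Y_k\le2\}$.

\begin{lem}\label{lem:lip}
On $\Omega_{6t}$ we have $\|W^t\|\le C_0+1$ and
\[
|\rho^t|\lesssim\sqrt n\,\kappa^t,\qquad\|D\theta^t\|\lesssim1,\qquad\|D\rho^t\|\lesssim\kappa^t.
\]
On $\Omega_{6t+3}$ we also have
\begin{equation}\label{eq:Dv}
Dv^t=-\eta J_t^\top D\rho^t+E_t,\qquad\|E_t\|\lesssim\alpha^{1/5}\kappa^t .
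\end{equation}
\end{lem}

\begin{proof}
The bound on $W^t$ follows from (C4). By (C6), all the $J_s$ and $\bar J_s$ that occur are within $C\alpha^{1/50}$ of $J_0$. A product of one of them with the transpose of another is therefore $\lambda_0P_0+O(\alpha^{1/50})$, and \eqref{eq:rec} gives $|\rho^{s+1}|\le\kappa|\rho^s|$.

Denote by a dot the derivative along a unit vector of $\g$. We have $\J(P_0\Psi)^\top\rho=(dp)^{-1/2}X^\top\diag(\rho)P_0\Psi$ and $\bar X^\top\rho=0$. Hence $\dot v^s=-\eta J_s^\top\dot\rho^s+e_s$, where
\[
e_s=-\frac\eta{\sqrt{dp}}\Bigl(\dot X^\top\diag(\rho^s)P_0\Psi_s+X^\top\diag(\rho^s)\bigl[\sigma''(XW^s)A\odot(\dot XW^s+X\dot W^s)\bigr]\Bigr).
\]
The terms with $\dot X$ are at most $Cd^{-1}|\rho^s|_4(\|P_0\Psi_s\|_{2\to4}+\|X\|_{2\to4})\lesssim\alpha^{1/4-1/50}\kappa^s$, by (C1) and (C2). In the term with $\dot W^s$, column $r$ is the matrix of (C3) applied to $a_r\dot w_r^s$. Thus
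\begin{equation}\label{eq:es}
|e_s|\lesssim\alpha^{1/5}\kappa^s(1+|\dot\theta^s|).
\end{equation}

Differentiating $\bar X^\top\rho^s=0$ gives $|P\dot\rho^s|\lesssim|\rho^s|/\sqrt n\lesssim\kappa^s$. To control $P^\perp\dot\rho^s$, write $\rho^s=f^s-y-\beta_0^s\mathbf 1-X\beta^s$ with $f^s=f(X;W^s)$. Then
\[
P^\perp\dot\rho^s=P^\perp\Bigl(J_s\dot\theta^s+p^{-1/2}\bigl(\dot x_i\cdot W^s\psi_i^s\bigr)_i-\dot y-\dot X\beta^s\Bigr).
\]
For $s=0$ this is $O(1)$ by Lemma \ref{lem:init}. Between times $s$ and $s+1$ the second term changes by $O(\|V^s\|)$. Next, $P_0(f^{s+1}-f^s)=\bar J_sv^s+p^{-1/2}P_0XV^s\bar\psi$, where $\bar\psi$ is the mean of the rows of $\bar\Psi_s$. Since $P\rho^s=0$, we have $|P\bar J_sv^s|\lesssim\alpha^{1/50}|\rho^s|$. Therefore $|\beta^{s+1}-\beta^s|\lesssim\alpha^{1/50}\kappa^s$. Finally,
\[
J_{s+1}\dot\theta^{s+1}-J_s\dot\theta^s=-\eta J_{s+1}J_s^\top\dot\rho^s+J_{s+1}e_s+(J_{s+1}-J_s)\dot\theta^s.
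\]
Altogether,
\begin{align*}
|P^\perp\dot\rho^{s+1}|&\le\bigl(|1-\eta\lambda_0|+C\alpha^{1/50}\bigr)|P^\perp\dot\rho^s|+C\alpha^{1/50}\kappa^s(1+|\dot\theta^s|),\\
|\dot\theta^{s+1}|&\le|\dot\theta^s|+C|P^\perp\dot\rho^s|+C\kappa^s+C\alpha^{1/5}\kappa^s|\dot\theta^s|.
\end{align*}
If $|P^\perp\dot\rho^u|\le C_1\kappa^u$ for $u\le s$, the second line gives $|\dot\theta^{s+1}|\lesssim1+C_1$. For small $\alpha$, the first line then gives $|P^\perp\dot\rho^{s+1}|\le C_1\kappa^{s+1}$. This proves the bounds by induction, and \eqref{eq:Dv} follows from \eqref{eq:es}.
\end{proof}

\subsection{Recovering the conditions}

\begin{lem}\label{lem:step}
For $k\le6(T+1)$ we have $|\nabla Y_k|\le d^{-1/60}$ on $\Omega_{k-1}$. If $\Omega_{k-1}^c$ is negligible, then $\E Y_k\le\frac12$.
\end{lem}

\begin{proof}[Proof for \textup{(C1)--(C5)}]
We bound the gradient and the mean of each left side, using Lemma \ref{lem:lip}.

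(C1). The gradient is $O(\kappa^t)$. The $\rho_i^t$ are exchangeable with sum zero, so they are centered. By \eqref{eq:poincare}, $\E|\rho^t|_8\lesssim n^{1/8}\kappa^t$.

(C2). For a unit vector $c$, we have $|\dot\Psi_tc|_4\lesssim1+\|X\|_{2\to4}\sum_r|c_r||\dot w_r^t|\lesssim1$. This bounds the gradient. By exchangeability $\E P_0\Psi_t=0$, so \eqref{eq:pisier} and \eqref{eq:net} bound the mean by $C(n^{1/4}+\sqrt p)\lesssim\sqrt d$.

(C3). For a unit vector $u$, the gradient of $\sum_i\rho^t_i\sigma''(w\cdot x_i)(u\cdot x_i)^2$ is at most $Cd(\kappa^t+|\rho^t|_\infty)$. By (C1) this is at most $C\alpha^{-1/100}d^{5/4}\kappa^t$. Since $\sum_i\rho_i^t=0$, Lemma \ref{lem:mult} bounds the mean by $C\alpha^{-1/100}\sqrt{nd}\,\kappa^t\lesssim\alpha^{0.49}d^{3/2}\kappa^t$.

(C4). The gradient is $O(d^{-1/2}\kappa^t)$ by \eqref{eq:Dv}. The rotation $-I$ shows that $\E v^t=0$. We regard $v^t$ as a $d\times p$ matrix and apply \eqref{eq:pisier} and \eqref{eq:Dv}. With $g$ standard Gaussian in $\R^n$,
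\[
\E\|v^t\|\lesssim\kappa^t\,\E\|J_t^\top g\|+\alpha^{1/5}\kappa^t\sqrt d .
\]
The Gaussian matrix $J_t^\top g=(dp)^{-1/2}X^\top\diag(P_0g)P_0\Psi_t$ has row and column variances at most $\frac Cp(\|X\|^2+\|P_0\Psi_t\|^2)\lesssim\alpha^{1/2-1/50}d$. Its covariance operator has norm $\|J_t\|^2\lesssim1$. So \eqref{eq:BBvH} gives $\E\|V^t\|\lesssim\alpha^{1/5}\kappa^t$.

(C5). Each entry of $XV^t$ has gradient $O(\kappa^t)$. By exchangeability its mean is that of the corresponding entry of $\frac1n\mathbf 1^\top XV^t$, which is $O(\kappa^t)$. Now \eqref{eq:poincare} with $q=1000$ gives $\E\|XV^t\|_\infty=o(M\kappa^t)$.
\end{proof}

Condition (C6) rests on the following criterion. We write $\tr$ for the normalized trace. Let $\delta=d^{-1/20}$ and $\omega(s)=\delta+\delta\log(1+e^{s/\delta})$. This function is increasing and $1$-Lipschitz, with $\omega(s)\ge\max(s,\delta)$ and $\omega(0)\le2\delta$.

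\begin{lem}\label{lem:SD}
Let $F=\sum_ag_aE_a(\g)$ be a symmetric matrix of size $N\lesssim d^2$, where the $g_a$ are distinct coordinates of $\g$ and the $E_a$ are symmetric. Fix $\varsigma>0$. Choose $z\in\R$ so that $\Res=\omega(z-F)^{-1}$ satisfies $\E\tr\Res^{100}=\varsigma^{-100}$. Suppose that, outside a negligible event,
\[
\Bigl\|\sum_a\partial_aE_a\Bigr\|\lesssim\varsigma,\qquad\Bigl\|\sum_a(\partial_aF)^2\Bigr\|\lesssim1,\qquad\Bigl\|\sum_aE_a\Res^2E_a\Bigr\|\lesssim\varsigma^2 .
\]
Then $\lambda_{\max}(F)\lesssim\varsigma$ with probability $1-O(d^{-1})$.
\end{lem}

\begin{proof}
Put $k=100$. The number $z$ exists by continuity. Since $(z-F)\Res\preceq I$, H\"older's inequality gives $\E\tr F\Res^k\ge(z-\varsigma)\varsigma^{-k}$. On the other hand, integration by parts gives
\[
\E\tr F\Res^k=\sum_a\E\tr(\partial_aE_a)\Res^k+\sum_a\E\tr E_a\partial_a(\Res^k).
\]
The first sum is $O(\varsigma^{1-k})$. For the second we work in an eigenbasis of $F$, and write $\Res_u$ for the eigenvalues of $\Res$. The divided differences of $\lambda\mapsto\omega(z-\lambda)^{-k}$ are at most $k(\Res_u\Res_v^k+\Res_v\Res_u^k)$. By Cauchy--Schwarz,
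\[
\Bigl|\sum_a\Tr E_a\partial_a(\Res^k)\Bigr|\le2k\Bigl(\sum_{a,u,v}(E_a)_{uv}^2\Res_u^2\Res_v^k\Bigr)^{1/2}\Bigl(\sum_{a,u,v}(\partial_aF)_{uv}^2\Res_v^k\Bigr)^{1/2}\lesssim\varsigma\Tr\Res^k .
\]
Hence $z\lesssim\varsigma$. If $\lambda_{\max}(F)\ge z$ then $\Tr\Res^k\ge(2\delta)^{-k}$, and this has probability at most $N(2\delta/\varsigma)^k=O(d^{-1})$.
\end{proof}

\begin{lem}\label{lem:C6}
Fix $s\in[0,1]$ and let $W'=W^t+sV^t$. Put $\hat F=\kappa^{-t}\J^\circ(\Psi(W')-\Psi_t)$. On $\Omega_{6t+5}$, the derivative of $\hat F$ along any unit vector has norm $O(Md^{-1/2})$. If $\Omega_{6t+5}^c$ is negligible, then $\E\|\hat F\|\lesssim\alpha^{1/24}$.
\end{lem}

Taking $s=1$, and also integrating over $s$, completes the proof of Lemma \ref{lem:step}.

\begin{proof}
Let $\Upsilon=\kappa^{-t}(\Psi(W')-\Psi_t)$ and let $\psi_i$ be the rows of $P_0\Upsilon$. By (C4), $|\psi_i|\lesssim\alpha^{1/6}\sqrt d$. We have
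\begin{equation}\label{eq:dUps}
\dot\Upsilon=\sum_{l=1,2}B^l\odot(\dot XU^l+X\dot U^l),
\end{equation}
where
\[
B^1=\kappa^{-t}\bigl(\sigma''(XW')-\sigma''(XW^t)\bigr)A,\quad U^1=W^t,\qquad B^2=\sigma''(XW')A,\quad U^2=s\kappa^{-t}V^t .
\]
Write $B_i$ for the rows and $B_{\cdot r}$ for the columns of $B$. By (C4), (C5), \eqref{eq:X3} and Lemma \ref{lem:lip}, both pairs $(B,U)$ satisfy
\begin{equation}\label{eq:BU}
\begin{gathered}
|B_i|\lesssim\sqrt d,\qquad|B_{\cdot r}|+\|\diag(B_{\cdot r})X\|\lesssim\sqrt n,\qquad\|B\|_\infty\lesssim M,\\
\|U\|+\sqrt d\,\|\dot U\|_\F\lesssim1 .
\end{gathered}
\end{equation}
We also have $|B^1_i|\lesssim\alpha^{1/6}\sqrt d$. By \eqref{eq:Dv}, the Hilbert--Schmidt norm of $DU^2$ is at most $Cd^{-1/2}(\sqrt n+\alpha^{1/5}d)\lesssim\alpha^{1/5}\sqrt d$.

\emph{Feature matrices.} For a unit vector $c$, \eqref{eq:dUps} and \eqref{eq:BU} give $|\dot\Upsilon c|\lesssim\sqrt{n/d}$. In a standard Gaussian direction $\g'$, the mean of $|D\Upsilon[\g']c|^2$ is at most $C\sum_{l,i,r}c_r^2(B^l_{ir})^2\lesssim n$. Since $\E P_0\Upsilon=0$, \eqref{eq:pisier} and \eqref{eq:net} give $\E\|P_0\Upsilon\|\lesssim\sqrt n$. The derivatives of $B^1$ and $B^2$ have the same form, with $\sigma'''$ in place of $\sigma''$. By \eqref{eq:poincare}, outside a negligible event,
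\begin{equation}\label{eq:feat}
\|P_0\Upsilon\|+\|P_0B^1\|+\|P_0B^2\|\lesssim\sqrt n .
\end{equation}

\emph{The derivative of $\hat F$.} Up to the factor $P_0$ on the left, it is a sum of terms of four kinds:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item the operator with rows $(dp)^{-1/2}\dot x_i\otimes\psi_i$;
\item the operator with rows $-(dp)^{-1/2}x_i\otimes\frac1n\dot\Upsilon^\top\mathbf 1$;
\item $\J(B\odot\dot XU)$;
\item $\J(B\odot X\dot U)$.
\end{enumerate}
Terms (a) and (c) have Frobenius norm $O(Md^{-1/2})$. Term (b) has norm $O(\|\dot\Upsilon\|/\sqrt n)=O(d^{-1/2})$. Term (d) maps $\Delta$ to a vector of norm at most $Cd^{-1}M\|X\|_{2\to4}^2\sum_r|\Delta_r||\dot U_r|$. This proves the first claim.

Let $F$ be the symmetric dilation of $\hat F$. It has the form required in Lemma \ref{lem:SD}, with $g_a=x_{ij}$ and with $E_a$ the dilation of $(dp)^{-1/2}P_0e_i(e_j\otimes\psi_i)^\top$. We check the three hypotheses for $\varsigma=\alpha^{1/24}$.

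\emph{First hypothesis.} Test $\sum_a\partial_aE_a$ against unit vectors $u\perp\mathbf 1$ and $\Delta$. This gives
\[
(dp)^{-1/2}\sum_{i,j,r}u_i\Delta_{jr}\,\partial_{x_{ij}}(P_0\Upsilon)_{ir}.
\]
A term $B\odot\dot XU$ in \eqref{eq:dUps} contributes $(1-\frac1n)\sum_r(\Delta_r\cdot U_r)(u\cdot B_{\cdot r})$ to the sum. By \eqref{eq:feat} this is $O(\sqrt n)$.

A term $B\odot X\dot U$ contributes the trace pairing of $DU$ with the matrix $\mathcal Y$ whose $((i,j),(m,r))$ entry is $\Delta_{jr}u_ib^r_{im}$, where $b^r=P_0\diag(B_{\cdot r})X$. For $l=2$, the rows of $b^r$ have norm $O(\sqrt d)$. So $\|\mathcal Y\|_\F\lesssim\sqrt d$ and the pairing is $O(\alpha^{1/5}d)$. For $l=1$, the block of $\mathcal Y$ indexed by $r$ has rank at most $d$. The trace norm of $\mathcal Y$ is thus at most
\[
\sqrt d\sum_r|\Delta_r|\,\|\diag(u)b^r\|_\F\lesssim d\max_i|B^1_i|\lesssim\alpha^{1/6}d^{3/2}.
\]
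As $\|DU^1\|\lesssim d^{-1/2}$, the pairing is $O(\alpha^{1/6}d)$. Hence $\|\sum_a\partial_aE_a\|\lesssim\alpha^{1/6}\le\varsigma$.

\emph{Second hypothesis.} Take the derivative in a Gaussian direction $\g'$. For each resulting Gaussian matrix $Y$ of kind (a)--(d), we must bound $\|P_0\E'[YY^\top]P_0\|$ and $\|\E'Y^\top Y\|$. Both increase with the covariance, so we may replace $\dot U$ by a multiple of a Ginibre matrix.

For (a), the two norms are at most $\max_i|\psi_i|^2/p$ and $\|P_0\Upsilon\|^2/(dp)$. For (b), they are at most $C\E'|\frac1n\dot\Upsilon^\top\mathbf 1|^2$, which is $O(1)$ by \eqref{eq:BU}. For (c) and (d), the second norm is at most $C\max_r\|\diag(B_{\cdot r})X\|^2/(dp)$. For (c), the matrix $\E'YY^\top$ is diagonal with entries $O(|B_i|^2/p)$. For (d) and a unit vector $u\perp\mathbf 1$, we write $x_ix_i^\top=(x_ix_i^\top-I)+I$ and use Lemma \ref{lem:init}:
\[
u^\top\E'[YY^\top]u\lesssim d^{-3}\sum_r\Bigl\|\sum_iu_iB_{ir}x_ix_i^\top\Bigr\|_\F^2\lesssim d^{-3}\Bigl(d^2\max_i|B_i|^2+d\,\|P_0B\|^2\Bigr).
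\]
All of these quantities are $O(1)$.

\emph{Third hypothesis.} Let $\Pi_i=I_d\otimes\psi_i\psi_i^\top$, acting on the parameter block. For $m=2,4$ put
\[
\zeta_i^{(m)}=(dp)^{-1}\Tr(\Res^m\Pi_i),\qquad\upsilon_i^{(m)}=(P_0e_i)^\top\Res^m(P_0e_i).
\]
A positive semidefinite matrix is dominated by twice its block diagonal part. Therefore
\[
\Bigl\|\sum_aE_a\Res^2E_a\Bigr\|\lesssim\max_i\zeta_i^{(2)}+\frac{\|P_0\Upsilon\|^2}{dp}\max_i\upsilon_i^{(2)} .
\]
By exchangeability and \eqref{eq:feat}, $\E\zeta_i^{(4)}\lesssim\varsigma^{-4}$ and $\E\upsilon_i^{(4)}\lesssim\alpha^{-1}\varsigma^{-4}$. The map $F\mapsto\Res^4$ is $C\delta^{-5}$-Lipschitz in operator norm, because the derivative of $\omega^{-4}$ has a Fourier transform of $L^1$ norm $O(\delta^{-5})$. By the first claim and $|\dot\psi_i|\lesssim M$, both $\zeta_i^{(4)}$ and $\upsilon_i^{(4)}$ have gradient $O(d^{-1/5})$. So the bounds on their means hold for the variables themselves outside a negligible event. Cauchy--Schwarz now gives
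\[
\zeta_i^{(2)}\le\bigl(\zeta_i^{(4)}|\psi_i|^2/p\bigr)^{1/2}\lesssim\alpha^{1/6}\varsigma^{-2},\qquad\upsilon_i^{(2)}\le\bigl(\upsilon_i^{(4)}\bigr)^{1/2}\lesssim\alpha^{-1/2}\varsigma^{-2}.
\]
By \eqref{eq:feat}, the norm in question is $O(\alpha^{1/6}\varsigma^{-2})=O(\varsigma^2)$.

Lemma \ref{lem:SD} shows that $\|\hat F\|\lesssim\varsigma$ with probability $1-o(1)$. By the first claim $\|\hat F\|$ has variance $o(1)$, so the same bound holds for its mean.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conv}]
We show by induction on $k\le6(T+1)$ that $\P(\Omega_k^c)\le2\exp(-d^{c_0})$, for a small constant $c_0$ independent of $k$. Assume this for all indices below $k$. By Lemma \ref{lem:step} and the Poincar\'e inequality, $\P(Y_l>1)\lesssim d^{-1/30}$ for each $l\le k$. Thus $Y=\min(2,\max_{l\le k}Y_l)$ has mean at most $1+o(1)$.

Lemma \ref{lem:step} also gives $|\nabla Y|\le d^{-1/60}$ almost everywhere on $\Omega_0$, an event that does not depend on $k$. Applying \eqref{eq:poincare} with $q=d^{c_0}$ yields $\P(Y=2)\le e^{-q}$, which closes the induction. Lemma \ref{lem:lip} and (C6) now give the proposition up to time $T$.

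At time $T$ we have $|\rho^T|\lesssim d^{-9}$. The bounds for terms (b) and (d) above, with $B$ bounded, show that on $\Omega_0$
\[
\|\J^\circ(\Psi(W))-\J^\circ(\Psi(W'))\|\lesssim\|W-W'\|_\F\qquad\text{for all }W,W'.
\]
By induction on $t\ge T$, the iterates stay within $Cd^{-9}$ of $W^T$, and \eqref{eq:rec} keeps giving $|\rho^{t+1}|\le\kappa|\rho^t|$.
\end{proof}

\section{Convergence to the effective process}\label{sec:eff}

In this section $\gamma_1$ is arbitrary and the horizon $T$ is fixed. We write $Y\prec\Lambda$, or $Y=O_\prec(\Lambda)$, if $\|Y\|_{L^q}\le C_{q,\delta}d^\delta\Lambda$ for all $q,\delta>0$. For matrices, $O_\prec$ refers to the Frobenius norm. An event is \emph{overwhelming} if its complement has probability $O(d^{-k})$ for every $k$. For variables of polynomial growth in $d$ and $|\g|$, the relation $Y\prec\Lambda$ means that $|Y|\le d^\delta\Lambda$ is overwhelming for each $\delta>0$.

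Let $\Pi$ remove from a function of $x$ its best affine approximation in $L^2(\mathcal N(0,I_d))$. Put $\tf=\Pi f$ and $\tilde y_i=\Pi f^*(x_i)+\tau\xi_i$. The \emph{centered algorithm} is
\[
\tilde\rho_i^t=\tf(x_i;\tilde W^t)-\tilde y_i,\qquad\tilde W^{t+1}=\tilde W^t-\frac\eta d\sum_i\tilde\rho_i^t\,\nabla\tf(x_i;\tilde W^t),\qquad\tilde W^0=W^0 .
\]

\begin{prop}\label{prop:finite}
For fixed $t$, we have $\mathrm{Train}(t)\to Q(t,t)$ and $\mathrm{Test}(t)\to\cE(t,t)$ in probability. Normalized traces of polynomials in the $\tilde W^s$, their transposes and the class projections have the same limits as for the effective process. For each $\delta>0$, the event $\|W^t-\tilde W^t\|_\F\le d^\delta$ is overwhelming.
\end{prop}

\subsection{A priori estimates}

Let $G:\R^m\to\R$ be smooth, with all derivatives of polynomial growth. Let $\V=(V^1,\dots,V^m)$ be $d\times p$ matrices, and let $(b_r)$ be bounded and constant on classes. We consider the networks
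\[
f_G(x;\V)=p^{-1/2}\sum_rb_r\,\Pi[G(z_r)],\qquad z_r=(V^1_r\cdot x,\dots,V^m_r\cdot x).
\]
Derivatives in the weights commute with $\Pi$. Gaussian integration by parts gives
\begin{equation}\label{eq:grad}
\nabla_{V^j}f_G=p^{-1/2}\bigl(x\phi(x)^\top-U-\Lambda(x)\bigr),\qquad\phi_r=b_r\bigl(\partial_jG(z_r)-\E\partial_jG(z_r)\bigr).
\end{equation}
Here $U=\E x\phi^\top$ has columns $\E\nabla\phi_r$, and $\Lambda(x)$ has columns $\E[\nabla^2\phi_r]x$.

Fix $k\le n$ and $L=d^\delta$. Call $\V$ \emph{admissible} if $\|V^j\|\le L$ and $|V^j_r\cdot x_i|\le L$ for $i\le k$. When $G=\sigma$ the second condition is not required. Let $\mathbf f=(f_G(x_i;\V))_{i\le k}$.

\begin{lem}\label{lem:unif}
With overwhelming probability, the following bounds hold for all admissible $\V$, all directions of unit Frobenius norm and all $\rho\in\R^k$. The exponent $C$ does not depend on $\delta$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
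\item $|D_\V\mathbf f[\Delta]|+|D^2_\V\mathbf f[\Delta,\Delta']|\le L^C\sqrt d$.
\item $|D_X\mathbf f[\dot X]|\le L^C$ and $|\rho\cdot D_XD_\V\mathbf f[\dot X,\Delta]|\le L^C\sqrt d\,|\rho|_\infty$.
\item Let $\rho^\circ(\g)$ be rotation invariant with $|\rho^\circ|_\infty+\|D\rho^\circ\|\prec1$. If $|\rho-\rho^\circ|\le L$ and $j\in\{2,3\}$, then $|\rho\cdot D^j_\V\mathbf f[\Delta_1,\dots,\Delta_j]|\le L^Cd$.
\end{enumerate}
\end{lem}

\begin{proof}
If $G\ne\sigma$, cut $G$ off smoothly at $|z|=L^2$. This leaves its values near the data unchanged and alters Gaussian means by an exponentially small amount. We may thus assume that the derivatives of $G$ of orders one to five are bounded by $L^C$. Then $\phi$ is $L^C$-Lipschitz. In this proof $\lesssim$ hides powers of $L$.

In \eqref{eq:grad}, $\langle\Delta,\Lambda(x)\rangle$ is a linear form in $x$ of norm $\lesssim1$. For the first bound in (a) it is therefore enough to show
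\[
\sum_i\bigl(x_i^\top\Delta\phi(x_i)-\E x^\top\Delta\phi\bigr)^2\lesssim d^2.
\]
Splitting the singular values dyadically, we may assume $\Delta=O_1\Sigma O_2^\top$, where $O_1,O_2$ have $h$ orthonormal columns and $\|\Sigma\|\le h^{-1/2}$. Let $\mathrm{pr}$ be the projection onto the ball of radius $r_h=L^C\sqrt h$ in $\R^h$. The function $\langle\mathrm{pr}(O_1^\top x),\Sigma\,\mathrm{pr}(O_2^\top\phi)\rangle$ has Lipschitz constant $\lesssim1$ and depends on $O(d^2)$ parameters. By Lemma \ref{lem:excess} it satisfies the required bound. It differs from $x^\top\Delta\phi$ by at most
\[
h^{-1/2}|\phi(x)|\,\bigl(|O_1^\top x|-r_h\bigr)_++L^C\bigl(|O_2^\top\phi(x)|-r_h\bigr)_+,
\]
whose mean is $o(1)$. The first excess depends on only $dh$ parameters, and $|\phi(x_i)|^2\lesssim d$. By Lemma \ref{lem:excess}, the squares of these differences sum to $\lesssim h^{-1}\cdot d\cdot dh+d^2$, as needed.

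The $j$-th derivative of $f_G$ is $p^{-1/2}\sum_rb_r\Pi[\partial^jG(z_r)\prod_l(\Delta_{l,r}\cdot x)]$, and $\sum_r\prod_l|\Delta_{l,r}|\le1$ for $j\ge2$. As $\|X\|_{2\to2j}\lesssim\sqrt d$, we get $|D_\V^j\mathbf f|\lesssim d^{(j-1)/2}$ for $j=2,3$. This completes (a) and reduces (c) to the case $\rho=\rho^\circ$. That case follows from Lemma \ref{lem:mult}, applied to each neuron and to its affine part.

For (b), we have $|\nabla_xf_G(x_i)|\lesssim1$ directly. By \eqref{eq:grad}, $|\nabla_xD_\V f_G[\Delta]|\lesssim p^{-1/2}(|\Delta\phi(x)|+|\Delta^\top x|+1)$. By Lemma \ref{lem:excess}, the squares of this quantity at the $x_i$ sum to $\lesssim d$.
\end{proof}

A \emph{program} with $k$ samples has as inputs $x_1,\dots,x_k$, $\xi$, and finitely many independent Ginibre and GOE matrices, all of which we include in $\g$. It computes a fixed finite sequence of $d\times p$ matrices and of vectors in $\R^k$ by three operations:
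\begin{enumerate}[itemsep=0pt]
\item[(P)] a polynomial in earlier matrices, their transposes, and deterministic diagonal matrices constant on classes, or a linear combination of earlier vectors and $\xi$; all coefficients are bounded;
\item[(F)] the vector $(f_G(x_i;\V))_{i\le k}$;
\item[(B)] the matrix $d^{-1}\sum_{i\le k}\rho_i\nabla_{V^j}f_G(x_i;\V)$.
\end{enumerate}
The centered algorithm is a program. Differentiating a program, forwards or backwards, in a direction given by its matrices produces another program. Indeed, the derivative of $f_G$ in the direction $\V'$ is the network associated with $\nabla G(z)\cdot z'$, and the transpose of the derivative of (F) is an operation (B). A \emph{force} $h$ adds arbitrary matrices to the outputs of the matrix operations.

\begin{lem}\label{lem:prog}
Uniformly in $k\le n$, the matrices $V,V'$ and the vectors $\rho$ of a program satisfy the following.
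\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\|V\|+|V_r\cdot x_i|+|\rho_i|\prec1$.
\item $\sqrt d\,\|DV\|+\|D\rho\|\prec1$.
\item For each $\delta>0$, with overwhelming probability, on the ball $\|h\|_\F\le d^{\delta-1/2}$, the first two derivatives of $V$ in $h$ are at most $d^{C\delta}$. The spaces carry Frobenius norms.
\item $V_r\cdot V'_{r'}\prec d^{-1/2}$ for $r\ne r'$.
\end{enumerate}
\end{lem}

\begin{proof}
Measure weight matrices by $\sqrt d\|\cdot\|_\F$, and vectors and $X$ by Euclidean norms. By Lemma \ref{lem:unif}, each operation then has first derivatives at most $L^C$ in all its arguments. Its second derivatives in the weights and vectors are at most $L^Cd^{-1/2}$. This holds when the matrices are admissible and the vectors are as in Lemma \ref{lem:unif}(c). These conditions persist, with a larger $L$, under perturbations of size $d^{C\delta}$ in the same norms.

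We induct on the length of the program, for all $k$ at once. By the chain rule, (i) and (ii) for the earlier variables give (ii) and (iii) for the new one. A new matrix is centered, by the rotation $-I$. So (ii), \eqref{eq:pisier} and \eqref{eq:net} give $\|V\|\prec1$.

Let $V^{(i)}$ be computed without sample $i$. Restoring that sample amounts to forces $d^{-1}\rho_i\nabla f_G(x_i;\V)$, which involve only earlier variables and are $O_\prec(d^{-1/2})$. By (iii),
\begin{equation}\label{eq:loo}
\|V-V^{(i)}\|_\F\prec d^{-1/2}.
\end{equation}
Since $V^{(i)}$ is independent of $x_i$, this gives $V_r\cdot x_i\prec1$. Likewise $f_G(x_i;\V^{(i)})\prec1$ by \eqref{eq:poincare}. Since $\|\nabla_\V f_G\|_\F\prec\sqrt d$, we get $f_G(x_i;\V)\prec1$. This proves (i).

In (iv), the fluctuations are $O_\prec(d^{-1/2})$ by (ii). The law is invariant under permutations of neurons within classes. We may therefore compute the mean by averaging $V'_{r'}$ over its class with $r$ removed, and this average has norm $O_\prec(p^{-1/2})$.
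\end{proof}

\begin{lem}\label{lem:quad}
Consider two gradients $\nabla f_G$ and $\nabla f_{G'}$ as in \eqref{eq:grad}, with features $\phi,\phi'$ and matrices $U,U'$. Suppose that their weights are matrices of a program and that $x$ is a new sample. Let $\mathcal A$ be an operator on $\R^{d\times p}$, independent of $x$, with $\|\mathcal A\|\prec1$. Put $\varkappa_r=\E_x\phi_r\phi_r'-U_r\cdot U_r'$. Then
\[
\frac1d\langle\nabla f_{G'},\mathcal A\nabla f_G\rangle=\frac1p\E_H\langle HU',\mathcal A[HU]\rangle+\frac1p\sum_r\varkappa_r\,\E_Z\bigl(Z^\top\mathcal A[Z]\bigr)_{rr}+O_\prec(d^{-1/2}).
\]
\end{lem}

\begin{proof}
The terms $U$ and $\Lambda(x)$ in \eqref{eq:grad} are $O_\prec(\sqrt d)$ and can be dropped. The form $\langle x\phi'^\top,\mathcal A[x\phi^\top]\rangle$ has gradient $O_\prec(d^{3/2})$ in $x$, so it can be replaced by its mean. We have
\[
\E\,x_jx_l\phi_r\phi'_{r'}=\delta_{jl}\E\phi_r\phi'_{r'}+\E\,\partial_j\partial_l(\phi_r\phi'_{r'}).
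\]
For $r\ne r'$, we expand Gaussian means in the overlaps of the two neurons, which are $O_\prec(d^{-1/2})$. This gives $\E\phi_r\phi'_{r'}=U_r\cdot U'_{r'}+O_\prec(d^{-1})$. The other products factorize up to $O_\prec(d^{-1/2})$ times a matrix of bounded rank. Therefore
\[
\E\,x_jx_l\phi_r\phi'_{r'}=\bigl(\delta_{jl}U_r\cdot U'_{r'}+U_{lr}U'_{jr'}\bigr)+\delta_{jl}\delta_{rr'}\varkappa_r+U_{jr}U'_{lr'}+\text{error}.
\]
The $(r,r')$ block of the error is $O_\prec(d^{-1/2})$ for $r\neq r'$ and $O_\prec(1)$ for $r=r'$. The whole error is thus $O_\prec(\sqrt d)$, and its pairing with $\mathcal A$ is $O_\prec(d^{3/2})$. The third term contributes $O_\prec(d)$. The bracket equals $d\,\E_H(HU)_{jr}(HU')_{lr'}$.
\end{proof}

\subsection{Replacing one sample}

To read the responses $\mu$ and $\nu$ from correlations, we add a small probe. Put $\varepsilon=d^{-1/(4T+4)}$, and take independent GOE matrices $\hat H^t$ and Ginibre matrices $\hat Z^t$. The \emph{hybrid} $(k,j)$ is the program
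\begin{multline*}
W^{t+1}=W^t-\frac\eta d\sum_{i\le k}\bigl(\tf(x_i;W^t)-\tilde y_i\bigr)\nabla\tf(x_i;W^t)\\
-\frac{\eta j}{dp}\,\mathcal D^t-\eta\sqrt{\frac j{dp}}\bigl(H^tW^t\Gamma^t+\Xi^t\bigr)+\varepsilon\bigl(\hat H^tW^t\Gamma^t+\hat Z^t\bigr).
\end{multline*}
In this subsection $W^t$ denotes the iterates of a hybrid, and $\mathcal D^t$ is evaluated at these iterates. All hybrids use the same deterministic coefficients. These are defined as in Definition \ref{def:eff} from the hybrid $(0,n)$, using expectations at finite $d$ in place of limits. By Wick's formula and induction on $t$, they converge to the coefficients of the effective process.

The \emph{order parameters} of a hybrid are the expected values, for that hybrid, of the diagonal entries and traces that appear in Definition \ref{def:eff}. They are the diagonal entries of $W^{t\top}W^s$ and $W^{t\top}(S^s-S^*)W^t$, those defining $\mu$ and $\nu$, and the trace in $\cE$. Each of these quantities is a polynomial in matrices of a program and has gradient $O_\prec(d^{-1/2})$. So it is within $O_\prec(d^{-1/2})$ of its mean, also after averaging over $H$ and $Z$.

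Let $\epsilon_t$ be $d^{-1/2}$ plus the largest difference, over times up to $t$, between the order parameters of $(0,n)$ and those of a hybrid with $k+j\in\{n-1,n\}$. An \emph{observable} $\cO$ is $1/d$ times the trace of a monomial in the iterates, $W^*$, the probes and the class projections.

\begin{lem}\label{lem:swap}
Let $\cO$ involve iterates up to time $t+1$, and let $1\le k\le n$. Its means in the hybrids $(k,n-k)$ and $(k-1,n-k+1)$ differ by $O_\prec(d^{-2}\epsilon_t)$. Both are within $O_\prec(d^{-2})$ of its mean in the hybrid $(k-1,n-k)$.
\end{lem}

\begin{proof}
We obtain both hybrids from the base hybrid $(k-1,n-k)$ by adding forces $h^s$ to $W^{s+1}$. In the base hybrid, put $b^s=d\,\nabla_{h^s}\cO$ and $\mathcal H_{su}=d\,\nabla_{h^s}\nabla_{h^u}\cO$. Backward differentiation shows that $b^s$ is a matrix of a program. By Lemma \ref{lem:prog}, $\|b^s\|+\|\mathcal H_{su}\|+\|\G(s,u)\|\prec1$. Applying Lemma \ref{lem:prog}(iii) to $W^s$ and $b^s$, we get for $h=O_\prec(d^{-1/2})$
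\begin{align}
W^s(h)&=W^s+\sum_{u<s}\G(s,u)h^u+O_\prec(d^{-1}),\label{eq:T1}\\
d\bigl(\cO(h)-\cO(0)\bigr)&=\sum_s\langle b^s,h^s\rangle+\frac12\sum_{s,u}\langle h^s,\mathcal H_{su}h^u\rangle+O_\prec(d^{-3/2}).\label{eq:T2}
\end{align}

\emph{Adding a true sample $(x,\tilde y)$.} Here $h^s=-\frac\eta d\rho^s\nabla\tf(x;W^s(h))$, where $\rho^s=\tf(x;W^s(h))-\tilde y$. Put
\[
\rho_0^s=\tf(x;W^s)-\tilde y,\qquad\nabla^s=\nabla\tf(x;W^s),\qquad\ell^s=\langle b^s,\nabla^s\rangle.
\]
Let $\nabla\ell^s$ be the gradient of $\ell^s$ in $W^s$, with $b^s$ fixed. The first two derivatives of $\tf$ and $\ell^s$ in the weights are $O_\prec(\sqrt d)$, by Lemma \ref{lem:unif}(a). So \eqref{eq:T1} and \eqref{eq:T2} give
\begin{equation}\label{eq:cav}
\rho^s=\rho_0^s-\eta\sum_{u<s}\frac1d\langle\nabla^s,\G(s,u)\nabla^u\rangle\rho^u+O_\prec(d^{-1/2})
\end{equation}
and
\begin{multline}\label{eq:real}
d^2\bigl(\cO(h)-\cO(0)\bigr)=-\eta\sum_s\rho^s\ell^s+\frac{\eta^2}d\sum_{u<s}\rho^s\rho^u\langle\nabla\ell^s,\G(s,u)\nabla^u\rangle\\
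+\frac{\eta^2}{2d}\sum_{s,u}\rho^s\rho^u\langle\nabla^s,\mathcal H_{su}\nabla^u\rangle+O_\prec(d^{-1/2}).
\end{multline}

We evaluate the forms by Lemma \ref{lem:quad}. For $\nabla^s$, the matrix $U$ has columns $a_r\E\sigma''(w_r^s\cdot x)\,w_r^s$. For a pair $\nabla^s,\nabla^u$, we have $\varkappa_r=a_r^2[\sigma',\sigma']_2$, evaluated at $(w_r^s\cdot x,w_r^u\cdot x)$. The normalized form in \eqref{eq:cav} is thus $\chi(s,u)+O_\prec(\epsilon_t)$, and
\begin{equation}\label{eq:rho}
\rho^s=\sum_{u\le s}R(s,u)\rho_0^u+O_\prec(\epsilon_t).
\end{equation}

Next we compute covariances in $x$. Let $\hat S(W)=\sum_ra_r\E\sigma''(w_r\cdot x)\,w_rw_r^\top$. Then exactly
\begin{equation}\label{eq:cov}
\E_x\tf(x;W)\tf(x;W')=\frac1{2p}\Tr\hat S(W)\hat S(W')+\frac1p\sum_{r,r'}a_ra_{r'}[\sigma,\sigma]_3,
\end{equation}
where the bracket is evaluated at $(w_r\cdot x,w'_{r'}\cdot x)$. The same formula applies to the teacher. Gaussian interpolation shows that $[u,v]_j=O(|w\cdot w'|^j)$, with a constant polynomial in $|w|$ and $|w'|$, and that
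\begin{equation}\label{eq:rule}
\nabla_w[u,v]_j=[u'',v]_j\,w+[u',v']_{j-1}\,w' .
\end{equation}
By Lemma \ref{lem:prog}(iv), the terms $r\ne r'$ contribute $O_\prec(d^{-1/2})$ to \eqref{eq:cov} and to its derivative in the direction $b^s$. The terms $r=r'$ between student and teacher are also of this order. Indeed $w_r^s\cdot w_r^*\prec d^{-1/2}$, by the proof of Lemma \ref{lem:prog}(iv), because the iterates do not change when teacher neurons are permuted within a class. Therefore, averaging over the new sample,
\[
\E_x\rho_0^s\rho_0^u=\cE(s,u)+O_\prec(\epsilon_t),\qquad\E_x\rho_0^u\ell^s=\frac1p\langle b^s,\mathcal B^{su}\rangle+O_\prec(\epsilon_t).
\]
With \eqref{eq:rho} this gives $\E_x\rho^s\rho^u=Q(s,u)+O_\prec(\epsilon_t)$.

For $\nabla\ell^s$, the matrix $U'$ has columns $a_r\bigl(\E\sigma''(w_r^s\cdot x)\,b_r^s+\E\sigma^{(4)}(w_r^s\cdot x)\,(b_r^s\cdot w_r^s)\,w_r^s\bigr)$. Paired with $\nabla^u$, it has $\varkappa_r=a_r^2\,b_r^s\cdot\nabla_{w_r^s}[\sigma',\sigma']_2$. By Lemma \ref{lem:quad} and \eqref{eq:rule},
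\begin{gather*}
\frac1d\langle\nabla\ell^s,\G(s,u)\nabla^u\rangle=I_{su}+\frac1p\langle b^s,\mathcal C^{su}\rangle+O_\prec(\epsilon_t),\\
I_{su}=\frac1p\E_H\bigl\langle Hb^s\Gamma^s,\G(s,u)[HW^u\Gamma^u]\bigr\rangle .
\end{gather*}
Similarly $\frac1d\langle\nabla^s,\mathcal H_{su}\nabla^u\rangle=I'_{su}+O_\prec(\epsilon_t)$, where
\[
I'_{su}=\frac1p\E_H\langle HW^s\Gamma^s,\mathcal H_{su}[HW^u\Gamma^u]\rangle+\frac1p\E_Z\Tr\bigl(A^2[\sigma',\sigma']_2^{su}Z^\top\mathcal H_{su}[Z]\bigr).
\]
Up to $O_\prec(\epsilon_t)$, the mean of \eqref{eq:real} over the new sample is thus
\begin{equation}\label{eq:match}
-\frac\eta p\sum_s\langle b^s,\mathcal D^s\rangle+\eta^2\sum_{u<s}Q(s,u)I_{su}+\frac{\eta^2}2\sum_{s,u}Q(s,u)I'_{su}.
\end{equation}

\emph{Adding an effective sample.} Let $(H'^s,\Xi'^s)$ be an independent copy of the noise. Variances of independent Gaussians add, so the hybrid $(k-1,n-k+1)$ is realized by
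\[
h^s=-\frac\eta{dp}\,\mathcal D^s(W(h))-\frac\eta{\sqrt{dp}}\bigl(H'^sW^s(h)\Gamma^s+\Xi'^s\bigr).
\]
Insert \eqref{eq:T1} and this formula in \eqref{eq:T2}, and average over $H'$ and $\Xi'$. The drift gives the first term of \eqref{eq:match}. The part linear in the noise has mean zero. The correlation of $H'^s$ with $W^s(h)$ gives the second term, and the Hessian gives the third. The remaining terms contribute $O_\prec(d^{-1/2})$ to $d^2(\cO(h)-\cO(0))$. Since \eqref{eq:match} is $O_\prec(1)$, both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Gaussian integration by parts in the probes shows that, in every hybrid,
\[
\E(\hat Z^{s\top}W^t)_{rr}=\varepsilon\,\nu(t,s)_{rr},\qquad\E(W^{t\top}\hat H^sW^t)_{rr}=2\varepsilon\,\mu(t,s)_{rr},
\]
where $\mu$ and $\nu$ are the order parameters of that hybrid. Expected diagonal entries are constant on classes. So each order parameter is a linear combination of means of observables, with coefficients $O(1/\varepsilon)$. Summing Lemma \ref{lem:swap} over $k$ gives $\epsilon_{t+1}\prec\epsilon_t/\varepsilon$. Since $\epsilon_0=d^{-1/2}$, we get $\epsilon_T\prec d^{-1/4}$.

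Observables concentrate by Lemma \ref{lem:prog}(ii), so in the hybrid $(n,0)$ they have the same limits as in $(0,n)$. The proof of Lemma \ref{lem:swap} also shows that in $(n,0)$ the expected training and test errors tend to $Q(t,t)$ and $\cE(t,t)$. These errors concentrate as well. The derivative of $(n,0)$ in $\varepsilon$ is a program. Setting $\varepsilon=0$ therefore changes the weights in operator norm, and the residuals entrywise, by $O_\prec(\varepsilon)$. This proves the statements for the centered algorithm.

It remains to compare this algorithm with \eqref{eq:GD}. By Lemma \ref{lem:quad} and concentration, the normalized form in \eqref{eq:cav} is within $O_\prec(d^{-1/2})$ of a constant, also when $\varepsilon=0$. As $\rho_0^s$ is centered, induction on $s$ gives $\E\tilde\rho_i^s\prec d^{-1/2}$. By rotation invariance $\E X^\top\tilde\rho^s=0$. Each entry of $\bar X^\top\tilde\rho^s$ has gradient $O_\prec(d)$. Hence $|\bar X^\top\tilde\rho^s|\prec d^{3/2}$ and $|P\tilde\rho^s|\prec\sqrt d$.

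Now $P^\perp$ annihilates affine functions. So \eqref{eq:GD} is unchanged if $f$ and $y$ are replaced by $\tf$ and $\tilde y$. Suppose that $\|W^s-\tilde W^s\|_\F\prec1$; here and in the rest of the proof, bounds are meant with overwhelming probability. The segment between these matrices is admissible, and Lemma \ref{lem:unif}(a) gives $|\rho^s-\tilde\rho^s|\prec\sqrt d$. Parts (a) and (c) of that lemma show that the two updates differ by $O_\prec(1)$. This proves the last claim by induction, and the training errors have the same limit.

For the test error, let $\tilde\beta(W)=(\bar X^\top\bar X)^{-1}\bar X^\top(\tf(X;W)-\tilde y)$. Then
\begin{equation}\label{eq:test}
\mathrm{Test}(t)=\E_x\bigl(\tf(x;W^t)-\Pi f^*(x)\bigr)^2+|\tilde\beta(W^t)|^2+\tau^2,
\end{equation}
and the bounds above give $|\tilde\beta(W^t)|\prec d^{-1/2}$. By \eqref{eq:grad} and the Poincar\'e inequality,
\begin{equation}\label{eq:poplip}
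\E_x\bigl(\tf(x;W)-\tf(x;W')\bigr)^2\le\frac Cp(1+\|W\|+\|W'\|)^C\,\|W-W'\|_\F^2 .
\end{equation}
So the test errors also have the same limit.
\end{proof}

\section{The trained kernel and proof of the main result}\label{sec:final}

\begin{prop}\label{prop:spec}
For any $\gamma_1>0$ and fixed $t$, we have $\hat\varrho_t\to\varrho_t$ weakly in probability.
\end{prop}

\begin{proof}
By Proposition \ref{prop:finite},
\[
\frac1n\|\J(\Psi(W^t))-\J(\Psi(\tilde W^t))\|_\F^2\le\frac C{np}\|X(W^t-\tilde W^t)\|_\F^2\to0.
\]
Passing from $f$ to $\tf$ changes the Jacobian by rank at most $d+1$. It is therefore enough to consider the Gram matrix $\tilde K$ of the vectors $\Phi_i=d^{-1/2}\nabla\tf(x_i;\tilde W^t)$.

Define $\cQ$ as in \eqref{eq:Q}, with $\tilde W^t$ in place of $\W^t$ and with $\E|\tilde w_r^t|^2$ in place of $q(t,t)$. A power of $\cQ$ is a sum of maps $\Delta\mapsto B\Delta B'$ and $\Delta\mapsto B\Delta^\top B'$, where $B,B'$ are polynomials in the weights. Their traces are $\Tr B\Tr B'$ and $\Tr B^\top B'$. So the moments of $\cQ$ converge, by Proposition \ref{prop:finite}. The same computation for $\cQ_t$, whose norm is bounded with high probability, shows that $\pi_t$ exists and is the limiting eigenvalue distribution of $\cQ$.

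Fix $\zeta>0$ and put
\[
\Res=\Bigl(\sum_i\Phi_i\Phi_i^\top+\zeta\Bigr)^{-1},\qquad g=\tr\cQ\Res,\qquad\bar\Res=\Bigl(\frac{\alpha\cQ}{1+g}+\zeta\Bigr)^{-1}.
\]
Let $\Res_i$ be $\Res$ with the $i$-th summand removed. By \eqref{eq:loo} and Lemma \ref{lem:unif}(a), replacing $\tilde W^t$ by the weights trained without sample $i$ changes the matrix $(\Phi_j)_{j\le n}$ by $O_\prec(d^{-1/2})$ in operator norm. The same then holds for $\Res_i$, $\cQ$, $g$ and $\bar\Res$. After this replacement, and with $\Res_i$ in place of $\Res$ in $g$, Lemma \ref{lem:quad} applies. It gives
\[
\Phi_i^\top\Res_i\Phi_i=g+O_\prec(d^{-1/2}),\qquad\Phi_i^\top\Res_i\cQ\bar\Res\Phi_i=\tr(\cQ\Res\cQ\bar\Res)+O_\prec(d^{-1/2}).
\]
By the resolvent identity and the Sherman--Morrison formula,
\[
\tr\cQ(\bar\Res-\Res)=\frac1{dp}\sum_i\frac{\Phi_i^\top\Res_i\cQ\bar\Res\Phi_i}{1+\Phi_i^\top\Res_i\Phi_i}-\frac{\alpha\tr(\cQ\Res\cQ\bar\Res)}{1+g}=O_\prec(d^{-1/2}).
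\]
The $i$-th diagonal entry of $(\tilde K+\zeta)^{-1}$ is $\zeta^{-1}(1+\Phi_i^\top\Res_i\Phi_i)^{-1}$. Hence $\tr(\tilde K+\zeta)^{-1}=\zeta^{-1}(1+g)^{-1}+o(1)$, and this quantity solves \eqref{eq:MP} up to $o(1)$. Equation \eqref{eq:MP} reads $1=\zeta\mathfrak s+\int\lambda\mathfrak s(1+\gamma_1\lambda\mathfrak s)^{-1}\pi_t(d\lambda)$. The right side is strictly increasing in $\mathfrak s>0$, so the solution is unique and the transforms converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:conv} gives the decay of the training error, the convergence of $W^t$, and $|\theta^\infty-\theta^0|\lesssim\sqrt n$. The last bound is the upper bound in (i). Summing \eqref{eq:rec} over $t$ gives $\rho^0=-P^\perp\sum_t\bar J_tv^t$, so that
\[
|\rho^0|\lesssim|\theta^\infty-\theta^0|+\alpha^{1/50}\sqrt n .
\]
We have $|\rho^0|^2/n\to\cE(0,0)$. This number does not depend on $\gamma_1$, and it is positive because $\sigma$ is not a polynomial. For small $\gamma_*$ this gives the lower bound in (i).

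For (ii), Propositions \ref{prop:finite} and \ref{prop:spec} handle the times up to any fixed $t_0$. Let $t_0\le t\le\infty$. Both $\mathrm{Train}(t)$ and $Q(t,t)$ are $O(\kappa^{2t_0})$. The kernel $K(W^t)$ differs from $J_tJ_t^\top$ by rank $O(d)$, and $\|J_t-J_{t_0}\|\lesssim\kappa^{t_0}+d^{-1}$. Thus $d_L(\hat\varrho_t,\hat\varrho_{t_0})\lesssim\kappa^{t_0}+o(1)$.

For the test error we use \eqref{eq:test}. Since $\|W^t-W^{t_0}\|_\F\lesssim\sqrt d\,\kappa^{t_0}$, the first term changes by $O(\kappa^{t_0})$, by \eqref{eq:poplip}. For the second term, let $u$ be an affine function whose coefficient vector has norm one. Pairing $\bar X^\top D_W\tf[\Delta]$ with this vector gives
\[
p^{-1/2}\sum_ra_r\sum_iu(x_i)\,\Pi\bigl[\sigma'(w_r\cdot x)(\Delta_r\cdot x)\bigr](x_i).
\]
Each summand has mean zero for fixed $w_r$ and $\Delta_r$. By Lemma \ref{lem:mult} with $\rho=\mathbf 1$, the inner sum is at most $\mathcal Z\sqrt{nd}\,|\Delta_r|$, uniformly over bounded $w_r$, for a random variable $\mathcal Z$ of bounded mean. Hence
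\[
|\tilde\beta(W^t)-\tilde\beta(W^{t_0})|\lesssim\mathcal Z\sqrt{d/n}\,\|W^t-W^{t_0}\|_\F\lesssim\mathcal Z\kappa^{t_0}
\]
for all $t\ge t_0$ at once.

These estimates pass to the limit at each fixed $t$. They show that $\cE(t,t)$ and $\varrho_t$ are Cauchy sequences, and that the supremum in (ii) over $t\ge t_0$ is small in probability when $t_0$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:odd}]
For odd $\sigma$, the matrices $c_2^t$, $c_4^t$, $\Gamma^t$, $S^t$ and $S^*$ vanish. So \eqref{eq:eff} is linear with scalar coefficients, and $\G(t,s)$ is multiplication by $\nu(t,s)$. Differentiating \eqref{eq:eff} gives the equation for $\nu$. The part of $\W^s$ that depends on the noise is $-\eta\sqrt{\gamma_1}\sum_{u<s}\nu(s,u)\Xi^u$. Pairing \eqref{eq:eff} with $\W^s$ then gives the equation for $q$.
\end{proof}

\appendix
\section{A few Gaussian estimates}\label{app}

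We use Gaussian concentration and the inequalities of Sudakov--Fernique and Chevet in the form given in \cite{Ver}. Let $F(\g)$ be locally Lipschitz, of polynomial growth together with its derivative, and with values in a finite-dimensional normed space. Let $\g'$ be an independent copy of $\g$. Pisier's inequality \cite[Theorem 2.2]{Pis} states that for $q\ge1$
\begin{equation}\label{eq:pisier}
\E\|F-\E F\|^q\le(\pi/2)^q\,\E\|DF(\g)\g'\|^q .
\end{equation}
For real $F$ it gives the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\|F-\E F\|_{L^q}\le C\sqrt q\,\bigl\||\nabla F|\bigr\|_{L^q}.
\end{equation}
Given $\g$, the variable $DF(\g)\g'$ is Gaussian, and the moments of its norm increase with its covariance.

Let $Y$ be a centered Gaussian linear map from $\R^m$ to a normed space. Suppose that for each unit vector $c$, the variable $\|Yc\|$ has mean at most $a$ and is a $b$-Lipschitz function of the underlying standard Gaussians. A net of the sphere gives
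\begin{equation}\label{eq:net}
(\E\|Y\|^q)^{1/q}\le C_q(a+b\sqrt m).
\end{equation}
Now let $Y$ be a centered Gaussian matrix with at most $N$ rows and columns, and let $v^2$ be the norm of the covariance matrix of its entries. Then \cite[Theorem 1.2]{BBvH} implies
\begin{equation}\label{eq:BBvH}
\E\|Y\|\le C\bigl(\|\E YY^\top\|^{1/2}+\|\E Y^\top Y\|^{1/2}+v\log^{3/2}N\bigr).
\end{equation}
The next statement is a special case of the restricted isometry theorem of \cite{ALPT}. That theorem was applied to neural tangent kernels in \cite{SJL,BAM}.

\begin{thm}[\cite{ALPT}]\label{thm:ALPT}
Let $\Phi_1,\dots,\Phi_n\in\R^N$ be independent, with $n\le N$. Suppose that their one-dimensional marginals have bounded subexponential norm, and let $0<\epsilon<1$. Then
\[
\Bigl\|\frac1N(\Phi_i\cdot\Phi_j)_{i,j}-I\Bigr\|\le C\sqrt{\frac nN}\log\frac{eN}n+\epsilon
\]
with probability at least $1-Ce^{-c\sqrt n}-2\,\P(\max_i||\Phi_i|^2/N-1|\ge\epsilon)$.
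\end{thm}

\begin{lem}\label{lem:excess}
Consider a family of $1$-Lipschitz functions $F$ on $\R^d$, indexed by $m\ge d$ real parameters in a set of polynomial diameter. Suppose that $F(x)$ is Lipschitz in the parameters, with a constant polynomial in $d$ and $|x|$. Outside a negligible event, every $F$ in the family satisfies
\[
\sum_{i\le n}\bigl(|F(x_i)-\E F|-\log d\bigr)_+^2\le Cm\log d .
\]
\end{lem}

\begin{proof}
By Gaussian concentration, $\E\exp\bigl(\frac14(|F-\E F|-\log d)_+^2\bigr)\le1+2e^{-(\log d)^2/2}$. The $n$-th power of this bound is at most $2$. We conclude by Markov's inequality and a union bound over a $d^{-C}$-net of the parameters.
\end{proof}

We record some bounds on the data that hold outside a negligible event. Their constants depend only on an upper bound for $n/d^2$. First,
\begin{equation}\label{eq:X1}
\max_i|x_i|^2\le2d,\qquad\Bigl\|\frac1n\bar X^\top\bar X-I\Bigr\|\le\frac14,\qquad\|X\|_{2\to4}\le C\sqrt d,
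\end{equation}
where the last bound comes from Chevet's inequality. Next, for all unit vectors $u$,
\begin{equation}\label{eq:X2}
\sum_i\min(|u\cdot x_i|,M)^{16}\le Cn,\qquad\sum_i(u\cdot x_i)^2\mathbf 1_{|u\cdot x_i|>M}\le Cd\log d .
\end{equation}
The first bound is Hoeffding's inequality on a net, and the second is Lemma \ref{lem:excess}. Splitting according to whether $|u'\cdot x_i|>M$, we deduce that for all unit vectors $u,u'$
\begin{equation}\label{eq:X3}
\sum_i\bigl(1+\min(|u\cdot x_i|,M)\bigr)^8\bigl(1+|u'\cdot x_i|\bigr)^{8/3}\le Cn .
\end{equation}

\begin{lem}\label{lem:mult}
Let $G:\R^m\to\R$ and its first two derivatives be bounded by $\Lambda$. Let $r\ge1$ and $0\le j\le3$, and let $\rho(\g)\in\R^n$ be rotation invariant. Consider the functions
\[
\varphi(x)=G(w^1\cdot x,\dots,w^m\cdot x)\prod_{l\le j}(u_l\cdot x),\qquad|w^l|\le r,\quad|u_l|\le1.
\]
For fixed $q$, the $L^q$ norm of $\sup_\varphi|\sum_i\rho_i(\varphi(x_i)-\E\varphi)|$ is at most
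\[
C\Lambda r^2\Bigl(\sqrt{nd}\,\bigl\|\|D\rho\|+n^{-1/8}|\rho|_8\bigr\|_{L^{2q}}+d^{\max(j,2)/2}\log d\,\bigl\||\rho|_\infty\bigr\|_{L^{2q}}\Bigr).
\]
\end{lem}

\begin{proof}
Let $\bar\varphi$ be $\varphi$ with each factor $u_l\cdot x$ clipped smoothly at level $M$. By \eqref{eq:X2}, $\sum_i|\varphi-\bar\varphi|(x_i)\le C\Lambda d^{\max(j,2)/2}\log d$, and the means differ by an exponentially small amount. This accounts for the second term.

By rotation invariance, $\bar\varphi(x_i)$ may be replaced by its average over the sphere of radius $|x_i|$ when we compute $\E\rho_i(\bar\varphi(x_i)-\E\bar\varphi)$. The function $\bar\varphi$ depends on boundedly many linear forms, so this average has standard deviation $O(\Lambda rd^{-1/2})$. The mean of the sum is therefore bounded by the first term.

For the fluctuations we use \eqref{eq:pisier}. Given $\g$, we must bound the supremum of the Gaussian process
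\[
\sum_i(D\rho\,\g')_i\bigl(\bar\varphi(x_i)-\E\bar\varphi\bigr)+\sum_i\rho_i\,\nabla\bar\varphi(x_i)\cdot x_i' .
\]
By \eqref{eq:X3} and H\"older's inequality, this process and its derivatives along unit directions in $(w,u)$ have standard deviation at most $C\Lambda r\sqrt n\,(\|D\rho\|+n^{-1/8}|\rho|_8)$. The parameters range over a convex set of radius $O(r)$ in dimension $O(d)$. The Sudakov--Fernique inequality bounds the expected supremum by $Cr\sqrt d$ times this standard deviation, and Gaussian concentration gives the higher moments.
\end{proof}

\begin{thebibliography}{GTM+24}\small
\bibitem[ALPT11]{ALPT} R. Adamczak, A. Litvak, A. Pajor, N. Tomczak-Jaegermann, \emph{Restricted isometry property of matrices with independent columns and neighborly polytopes by random sampling}, Constr. Approx. 34 (2011).
\bibitem[BAM22]{BAM} S. Bombari, M. H. Amani, M. Mondelli, \emph{Memorization and optimization in deep neural networks with minimum over-parameterization}, NeurIPS (2022).
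\bibitem[BBvH23]{BBvH} A. Bandeira, M. Boedihardjo, R. van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).
\bibitem[BP25]{BP} L. Benigni, E. Paquette, \emph{Eigenvalue distribution of the Neural Tangent Kernel in the quadratic scaling}, arXiv:2508.20036.
\bibitem[BZ08]{BZ} Z. Bai, W. Zhou, \emph{Large sample covariance matrices without independence structures in columns}, Statist. Sinica 18 (2008).
\bibitem[CCM21]{CCM} M. Celentano, C. Cheng, A. Montanari, \emph{The high-dimensional asymptotics of first order methods with random data}, arXiv:2112.07572.
\bibitem[COB19]{COB} L. Chizat, E. Oyallon, F. Bach, \emph{On lazy training in differentiable programming}, NeurIPS (2019).
\bibitem[Dan20]{Dan} A. Daniely, \emph{Neural networks learning and memorization with (almost) no over-parameterization}, NeurIPS (2020).
\bibitem[DZPS19]{DZPS} S. Du, X. Zhai, B. P\'oczos, A. Singh, \emph{Gradient descent provably optimizes over-parameterized neural networks}, ICLR (2019).
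\bibitem[GTM+24]{GTM} C. Gerbelot, E. Troiani, F. Mignacco, F. Krzakala, L. Zdeborov\'a, \emph{Rigorous dynamical mean-field theory for stochastic gradient descent methods}, SIAM J. Math. Data Sci. 6 (2024).
\bibitem[GY22]{GY} E. Golikov, G. Yang, \emph{Non-Gaussian tensor programs}, NeurIPS (2022).
\bibitem[HL23]{HL} H. Hu, Y. M. Lu, \emph{Universality laws for high-dimensional learning with random features}, IEEE Trans. Inform. Theory 69 (2023).
\bibitem[HT05]{HT} U. Haagerup, S. Thorbj\o rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005).
\bibitem[JGH18]{JGH} A. Jacot, F. Gabriel, C. Hongler, \emph{Neural tangent kernel: convergence and generalization in neural networks}, NeurIPS (2018).
\bibitem[MBB26]{MBB} S. Martin, G. Biroli, F. Bach, \emph{High-dimensional analysis of gradient flow for extensive-width quadratic neural networks}, arXiv:2601.10483.
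\bibitem[MPV87]{MPV} M. M\'ezard, G. Parisi, M. Virasoro, \emph{Spin glass theory and beyond}, World Scientific (1987).
\bibitem[MU25]{MU} A. Montanari, P. Urbani, \emph{Dynamical decoupling of generalization and overfitting in large two-layer networks}, arXiv:2502.21269.
\bibitem[MZ22]{MZ} A. Montanari, Y. Zhong, \emph{The interpolation phase transition in neural networks: memorization and generalization under lazy training}, Ann. Statist. 50 (2022).
\bibitem[NLS26]{NLS} D. T. Nguyen, Y. M. Lu, S. Sen, \emph{Quantitative universality of approximate message passing for rank-one quadratic sensing}, arXiv:2610.05327.
\bibitem[OS20]{OS} S. Oymak, M. Soltanolkotabi, \emph{Toward moderate overparameterization: global convergence guarantees for training shallow neural networks}, IEEE J. Sel. Areas Inf. Theory 1 (2020).
\bibitem[Pis86]{Pis} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. 1206, Springer (1986).
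\bibitem[SJL19]{SJL} M. Soltanolkotabi, A. Javanmard, J. D. Lee, \emph{Theoretical insights into the optimization landscape of over-parameterized shallow neural networks}, IEEE Trans. Inform. Theory 65 (2019).
\bibitem[Ver18]{Ver} R. Vershynin, \emph{High-dimensional probability}, Cambridge University Press (2018).
\bibitem[ZBG26]{ZBG} S. Zhou, J. Barbier, S. Goldt, \emph{Mesoscopic learning dynamics of extensive-width neural networks}, arXiv:2610.23779.
\end{thebibliography}

\end{document}
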